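\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diag}{diag}
\newcommand\BMO{\mathrm{BMO}}

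\begin{document}

\title[Degenerate systems and Einstein metrics]{Degenerate elliptic systems at the critical weight and Einstein metrics with measurable conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35J70, 35J57, 35R05, 53C25}
\keywords{Degenerate elliptic systems, measurable boundary data, Carleson measures, Poincar\'e--Einstein metrics}

\begin{abstract}
We consider linear and quasilinear elliptic systems in the half space $\{x_d>0\}$, $d\ge4$, whose leading coefficients are $x_d^2$ times a uniformly elliptic matrix. We solve the Dirichlet problem with measurable data at the endpoint of the range of weights, where the weighted Sobolev estimates fail. As the main application, we prove that every uniformly elliptic measurable metric on $\bR^{d-1}$ with small mean oscillation is the conformal infinity of a complete Einstein metric. We also prove that the Einstein metrics near the hyperbolic metric are parametrized exactly by the measurable conformal structures near the standard one. This describes the small Einstein deformations of every complete hyperbolic manifold and gives a solvability criterion for the Beltrami system with measurable coefficients.
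\end{abstract}

\maketitle

\section{Introduction}

This paper concerns elliptic systems in $\bR^d_+=\{x=(x',x_d):x_d>0\}$ whose leading coefficients vanish like $x_d^2$ at the boundary. The goal is to solve them with boundary data that are only measurable. The chief example is the Einstein equation.

Let $n=d-1\ge3$ and $\cD_\alpha=x_dD_\alpha$. The indices $i,j,k$ run from $1$ to $n$, the indices $\alpha,\beta$ run from $1$ to $d$, and repeated indices are summed. Let $\sigma(x)$ be a symmetric $n\times n$ matrix with
\begin{equation}\label{ellip}
\nu I\le\sigma\le\nu^{-1}I,
\end{equation}
and put $a=\sigma^2$. We consider the scalar operator
\begin{equation}\label{scalar}
Lv=-\cD_d^2v+n\cD_dv-\cD_i(a_{ij}\cD_jv),
\end{equation}
the system
\begin{equation}\label{system}
\cL u=Lu+\sigma_{ki}B_k\cD_iu+Mu
\end{equation}
with constant matrices $B_k$ and $M$, and quasilinear systems whose linearization is $\cL$. When $\sigma=I$, $L$ is the nonnegative Laplacian of the hyperbolic metric $g_0=x_d^{-2}dx^2$.

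Dong and Ryu \cite{DR24} developed an $L_p$ theory for a class of scalar operators containing \eqref{scalar}, under a small mean oscillation condition on the coefficients. For $L$, they obtain unique solvability in Sobolev spaces with the weight $x_d^{\theta-1}$ when $-np<\theta<0$, without any boundary condition. This range is optimal \cite{DR25}. The upper restriction comes from $L1=0$: nonzero boundary values first appear at $\theta=0$. We call this weight \emph{critical}.

The nonlinear problem of Graham and Lee \cite{GL91}, one of the main reasons for studying such operators, is posed at the critical weight. Given a metric $G$ on the boundary, one looks for $g=x_d^{-2}\bar g$ with
\begin{equation}\label{einstein}
\Ric(g)=-ng\quad\text{in }\bR^d_+,\qquad \bar g=\diag(G,1)\quad\text{on }\partial\bR^d_+ .
\end{equation}
The conformal class of $G$ is called the conformal infinity of $g$. In a suitable gauge, \eqref{einstein} is a quasilinear system with leading coefficients $x_d^2\bar g^{\alpha\beta}$, so rough data mean rough coefficients. The known method subtracts an approximate solution, so that the remainder decays like a power of $x_d$ and falls inside the range of admissible weights. This uses derivatives of $G$. Since the linear theory needs only small mean oscillation, one may ask whether the nonlinear problem needs more.

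We show that it does not. Problem \eqref{einstein} is solvable for every uniformly elliptic measurable $G$ with small BMO seminorm (Theorem \ref{thm_bmo}). Moreover, measurable data are the right class: up to a diffeomorphism, \emph{every} Einstein metric near $g_0$ has a measurable conformal infinity and is determined by it (Theorem \ref{thm_class}). No decay at infinity is assumed there. Both results follow from a well-posedness theorem for general quasilinear systems at the critical weight (Theorem \ref{thm_quasi}). All of them require smallness, and we do not address large data.

The ideas and the plan are as follows. The results are stated in Section \ref{sec_main}. The data space consists of sums $h+\cD_\alpha F_\alpha$, where $h$ and $F$ satisfy $L_1$ and $L_2$ Carleson conditions. This space is stable under multiplication by solutions. It also contains the tangential first derivatives of solutions, because $\cD_i=[\cD_d,\cD_i]$. In Section \ref{sec_apriori}, we prove estimates with noncritical weights by Hardy's inequality and a slowly varying partition of unity, in the spirit of \cite{DR24}. Section \ref{sec_linear} treats the critical weight. The scalar equation is solved by lifting it to a uniformly elliptic equation in dimension $2d$. The coupling in \eqref{system} is not small, but it leaves an error of the form $D_i(x_dF_i)$, and $x_dF_i$ has a noncritical weight. Quasilinear systems are treated in Section \ref{sec_quasi}, and Einstein metrics in Section \ref{sec_einstein}.

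We now comment on earlier work. The weighted spaces of \cite{DR24} come from Krylov \cite{K99}, and the Fredholm theory for smooth coefficients is due to Mazzeo \cite{M91}. Graham and Lee \cite{GL91} solved \eqref{einstein} on the ball for metrics close to the round one in a $C^{m,\delta}$ norm with $m\ge2$. Biquard \cite{B00} and Lee \cite{L06} treated $C^{2,\delta}$ data and more general backgrounds. Bahuaud and Lee \cite{BL18} reached $C^{1,1}$ data, which is the lowest regularity for \eqref{einstein} that we know of. Rougher asymptotically hyperbolic metrics were studied in \cite{ALM22} in connection with the Yamabe problem. For $d=3$, Einstein metrics are hyperbolic, and the counterpart of Theorem \ref{thm_class} is the measurable Riemann mapping theorem \cite{AB60}.

Several tools are borrowed. Fixed point arguments in Carleson spaces were introduced for parabolic equations by Koch and Tataru \cite{KT01} and applied to the Ricci flow of bounded data by Koch and Lamm \cite{KL12}. Carleson conditions on the gradient of the coefficients are familiar from Kenig and Pipher \cite{KP01}. The separation of neutral and decaying components resembles Bamler's analysis of cusps \cite{B14}. The gauge is DeTurck's, used as in \cite{GL91}, and the coercivity of the linearized operator goes back to Koiso \cite{K78}.

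Finally, we fix some notation. We write $d\mu=x_d^{-1}dx$ and $dV=x_d^{-d}dx$. Each $\cD_\alpha$ is skew-symmetric with respect to $\mu$. For $x_0\in\partial\bR^d_+$, $B_r^+(x_0)$ is the half ball of radius $r$. Constants $N$ depend only on $d$, $\nu$, and the structure of the system, unless another dependence is indicated.

\section{Main results}\label{sec_main}

\subsection{Function spaces}

For a dyadic cube $Q\subset\bR^n$ of side $\ell$, let $W_Q=2Q\times(\ell/2,2\ell)$. Let $|f|_{m,Q}$ be the $C^{m,1/2}$ norm of $f(\ell\,\cdot)$ on $\ell^{-1}W_Q$. For $p=1,2$, set
\[
\|f\|_{T^m_\infty}=\sup_Q|f|_{m,Q},\qquad
\|f\|_{T^m_p}^p=\sup_R\frac1{|R|}\sum_{Q\subset R}|Q|\,|f|_{m,Q}^p,
\]
where $Q$ and $R$ are dyadic. Horizontal translations and dilations change these norms by bounded factors. We have
\begin{gather}
T^m_1\subset T^m_2\subset T^m_\infty,\qquad T^m_\infty\cdot T^m_p\subset T^m_p,\qquad T^m_2\cdot T^m_2\subset T^m_1,\label{prod}\\
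\int_{B^+_r(x_0)}|f|^p\,d\mu\le Nr^n\|f\|^p_{T^0_p}.\label{carleson}
\end{gather}
For functions supported in a strip $\{s\le x_d\le Ks\}$, the three norms are equivalent, with constants independent of $s$.

The space of data is
\[
\cY=\{h+\cD_\alpha F_\alpha:\ h\in T^0_1,\ F_\alpha\in T^1_2\},
\]
normed by the infimum of $\|h\|_{T^0_1}+\|F\|_{T^1_2}$ over all representations. We define the space $\cA$ by
\[
[v]=\|\cD v\|_{T^1_2}+\|\cD_dv\|_{\cY},\qquad \|v\|_{\cA}=\sup|v|+[v].
\]
These are Banach spaces, $T^0_1\subset\cY\subset T^0_2$, and $T^2_2\subset\cA\subset T^2_\infty$. By Lemma \ref{lem_trace} below, each $v\in\cA$ has a nontangential limit $\Tr v$ almost everywhere on $\bR^n$.

\subsection{Linear systems}

The unknown $u$ takes values in a Euclidean space $E$.

\begin{assumption}\label{ass_struct}
The matrix $M$ is symmetric and nonnegative. With $E_0=\ker M$ and $E_1=E_0^\perp$, each $B_k$ is skew-symmetric and maps $E_0$ into $E_1$. There is $\lambda_0>\max\{1,(n/2-1)^2\}$ such that, when $\sigma=I$,
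\[
\int\cL u\cdot u\,dV\ge\lambda_0\int|u|^2\,dV\quad\text{for all }u\in C_c^\infty(\bR^d_+;E).
\]
\end{assumption}

\begin{assumption}[$\gamma_0$]\label{ass_coeff}
The matrix $\sigma\in\cA$ satisfies \eqref{ellip} and $[\sigma]\le\gamma_0$.
\end{assumption}

We write $u=u_0+u_1$ according to $E=E_0\oplus E_1$. The solution space $\cX$ has the norm
\[
\|u\|_{\cX}=\|u\|_{\cA}+\|u_1\|_{\cY}.
\]
If $u\in\cX$, then $u_1\in T^2_2$, so $\Tr u$ takes values in $E_0$ by Lemma \ref{lem_trace}.

\begin{theorem}\label{thm_linear}
Let Assumption \ref{ass_struct} hold. There is $\gamma_0>0$ such that, under Assumption \ref{ass_coeff} $(\gamma_0)$, the following is true. For any $f\in\cY$ and $\phi\in L_\infty(\bR^n;E_0)$, there is a unique $u\in\cX$ with $\cL u=f$ and $\Tr u=\phi$. It satisfies
\[
\|u\|_{\cX}\le N(\|f\|_{\cY}+\|\phi\|_{L_\infty}).
\]
\end{theorem}

\subsection{Quasilinear systems}

Write $U=(\sigma,u)$ and consider the $E$-valued expression
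\begin{equation}\label{quasi}
\cF_\sigma[u]=A_{\alpha\beta}(U)\cD_\alpha\cD_\beta U+H(U,\cD U),
\end{equation}
where $A_{\alpha\beta}$ and $H$ are smooth for $\sigma>0$ and $|u|<1$.

\begin{assumption}\label{ass_quasi}
For each constant $\sigma$, every constant $u\in E_0$ with $|u|<1$ solves $\cF_\sigma[u]=0$, and the linearization of $\cF_\sigma$ at $u=0$ is $\cL$.
\end{assumption}

\begin{theorem}\label{thm_quasi}
Let Assumptions \ref{ass_struct} and \ref{ass_quasi} hold. There are $\gamma_0,\varepsilon_0>0$ such that, under Assumption \ref{ass_coeff} $(\gamma_0)$, the following is true.

$(i)$ For each $\phi\in L_\infty(\bR^n;E_0)$ with $\|\phi\|_{L_\infty}\le\varepsilon_0$, there is a solution $u_{\sigma,\phi}\in\cX$ of $\cF_\sigma[u]=0$, $\Tr u=\phi$. These solutions satisfy
\begin{align}
\|u_{\sigma,\phi}\|_{\cX}&\le N(\|\phi\|_{L_\infty}+[\sigma]),\label{est1}\\
\|u_{\sigma,\phi}-u_{\sigma',\phi'}\|_{\cX}&\le N(\|\phi-\phi'\|_{L_\infty}+\|\sigma-\sigma'\|_{\cA}).\label{est2}
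\end{align}

$(ii)$ Every solution of $\cF_\sigma[u]=0$ with $\|u\|_{T^2_\infty}\le\varepsilon_0$ equals $u_{\sigma,\phi}$ for some such $\phi$. In particular, it has nontangential limits almost everywhere.
\end{theorem}

\subsection{Einstein metrics}

An Einstein metric always means a solution of $\Ric(g)=-ng$. Let $\cW$ be the difference between the curvature tensor of $g$ and the tensor of constant curvature $-1$. For an Einstein metric, $\cW$ is the Weyl tensor.

\begin{theorem}\label{thm_bmo}
There is $\gamma_1=\gamma_1(d,\nu)>0$ with the following property. Let $G$ be a measurable symmetric matrix on $\bR^n$ with $\nu I\le G\le\nu^{-1}I$ and $[G]_{\BMO}\le\gamma_1$. Then there is a smooth complete Einstein metric $g=x_d^{-2}\bar g_G$ on $\bR^d_+$ such that $N^{-1}I\le\bar g_G\le NI$,
\[
\bar g_G\to\diag(G,1)\quad\text{nontangentially almost everywhere,}
\]
and
\begin{equation}\label{weyl}
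\sup|\cW|_g^2+\sup_{x_0,r}\,r^{-n}\int_{B_r^+(x_0)}|\cW|_g^2\,d\mu\le N[G]_{\BMO}^2 .
\end{equation}
Moreover, $\sup|\bar g_G-\bar g_{G'}|\le N\|G-G'\|_{L_\infty}$. If $G$ is uniformly continuous, then $\bar g_G$ is continuous up to the boundary.
\end{theorem}

A measurable conformal structure on $S^n=\bR^n\cup\{\infty\}$ has a unique representative $G$ with $\tr G^{-1}=n$. We identify it with the trace-free matrix $\phi=G^{-1}-I$. An isometry $P$ of $g_0$ acts on the boundary as a M\"obius map, and on $\phi$ by $P^*\phi=O^T(\phi\circ P)O$. Here $O$ is the orthogonal part of the derivative of the boundary map. This action preserves $\|\phi\|_{L_\infty}$.

H\"older norms of tensors are taken with respect to $g_0$ and are uniform over $\bR^d_+$. We call a diffeomorphism \emph{bounded} if it moves points by a bounded $g_0$-distance.

\begin{theorem}\label{thm_class}
There are $\varepsilon_1,\varepsilon_2>0$, depending only on $d$, for which the following holds.

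$(i)$ To each $\phi$ with $\|\phi\|_{L_\infty}\le\varepsilon_1$ there corresponds a smooth complete Einstein metric $g_\phi$, equal to $g_0$ for $\phi=0$, such that $x_d^2g_\phi\to\diag((I+\phi)^{-1},1)$ nontangentially almost everywhere. We have
\[
\|g_\phi-g_{\phi'}\|_{C^{2,1/2}}\le N\|\phi-\phi'\|_{L_\infty},
\]
and $P^*g_\phi=g_{P^*\phi}$ for every isometry $P$ of $g_0$.

$(ii)$ Let $g$ be any Einstein metric with $\|g-g_0\|_{C^{2,1/2}}\le\varepsilon_2$. Then there is exactly one pair $(\phi,\Psi)$, with $\|\phi\|_{L_\infty}\le\varepsilon_1$ and $\Psi$ a bounded diffeomorphism, such that $g=\Psi^*g_\phi$.
\end{theorem}

\begin{corollary}\label{cor_klein}
Let $\bR^d_+/\Gamma$ be any complete hyperbolic manifold. If $\phi$ is $\Gamma$-invariant and $\|\phi\|_{L_\infty}\le\varepsilon_1$, then $g_\phi$ descends to $\bR^d_+/\Gamma$. Every Einstein metric on $\bR^d_+/\Gamma$ within $\varepsilon_2$ of the hyperbolic metric in $C^{2,1/2}$ lifts to $\Psi^*g_\phi$, for a unique such $\phi$ and a unique bounded diffeomorphism $\Psi$ commuting with $\Gamma$.
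\end{corollary}

\begin{remark}
The constants do not depend on $\Gamma$. No finiteness condition and no bound on the injectivity radius is needed. A nonzero invariant $\phi$ gives, through its top eigenspace, an invariant field of proper tangent subspaces on a set of positive measure. Thus the hyperbolic metric is locally rigid whenever no such field exists. By Sullivan \cite{S81}, this is the case if $\Gamma$ acts conservatively on $S^n$.
\end{remark}

For smooth $G$, local conformal flatness is detected by the Weyl--Schouten tensors of $G$; see \cite{IM01}. For measurable $G$, the Weyl tensor of $g_\phi$ takes over this role.

\begin{corollary}\label{cor_beltrami}
There is $\varepsilon_3=\varepsilon_3(d)\in(0,\varepsilon_1]$ with the following property. Let $\|\phi\|_{L_\infty}\le\varepsilon_3$ and $G=(I+\phi)^{-1}$. There is a quasiconformal map $f:\bR^n\to\bR^n$ such that $(Df)^TDf$ is a scalar multiple of $G$ almost everywhere if and only if the Weyl tensor of $g_\phi$ vanishes.
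\end{corollary}

\section{Estimates with noncritical weights}\label{sec_apriori}

In Sections \ref{sec_apriori}--\ref{sec_quasi}, Assumptions \ref{ass_struct} and \ref{ass_coeff} $(\gamma_0)$ are in force, with $\gamma_0\le1$.

Let $W_Q^*=4Q\times(\ell/4,4\ell)$, and write $Q'\sim Q$ if $W_{Q'}$ meets $W_Q^*$. The principal part of $\cL$ is scalar, and $\sigma\in T^2_\infty$. Hence the interior Schauder estimates give, for $m=0,1$,
\begin{equation}\label{schauder}
|u|_{m+2,Q}\le N\sum_{Q'\sim Q}|\cL u|_{m,Q'}+\frac N{|Q|}\int_{W_Q^*}|u|\,d\mu .
\end{equation}
The same holds for $L+c$ with $c\ge0$.

We will often use the following compactness property. A bounded sequence in $T^m_p$, $\cY$, $\cA$, or $\cX$ has a locally uniformly convergent subsequence, and the limit obeys the same bound. This follows from the Arzel\`a--Ascoli theorem and Fatou's lemma, applied in the case of $\cY$ to the terms of a representation.

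Fix a smooth $\zeta_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
\[
\chi_l(x)=\zeta_0(|x|/l)\,(1-\zeta_0(lx_d)),\qquad l=1,2,\dots .
\]
These cutoffs have compact support in $\bR^d_+$, and $\cD\chi_l$ is bounded in $T^1_1$.

Let $\|\cdot\|$ be the norm of $L_2(dV)$, and let $\cH=\{u:u,\cD u\in L_2(dV)\}$. The space $C_c^\infty(\bR^d_+)$ is dense in $\cH$. Put
\[
\langle\nabla u,\nabla w\rangle=\cD_du\cdot\cD_dw+a_{ij}\cD_iu\cdot\cD_jw .
\]
The bilinear form of $\cL$ is
\[
\cB(u,w)=\int\big(\langle\nabla u,\nabla w\rangle+\sigma_{ki}B_k\cD_iu\cdot w+Mu\cdot w\big)\,dV .
\]
It satisfies G\aa rding's inequality $\|\cD u\|^2\le N\cB(u,u)+N\|u\|^2$. Since $B_ku\cdot u=0$, for scalar $\eta$ we have
\begin{equation}\label{ims}
\cB(\eta u,\eta u)=\cB(u,\eta^2u)+\int|\nabla\eta|^2|u|^2\,dV .
\end{equation}

\begin{lemma}\label{lem_coercive}
Let $0<\lambda<\lambda_0$. If $\gamma_0$ is small enough, depending also on $\lambda$, then $\cB(u,u)\ge\lambda\|u\|^2$ for all $u\in\cH$.
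\end{lemma}

\begin{proof}
For constant $\sigma$, a linear change of $x'$ reduces to $\sigma=I$. In that case $\cB(u,u)\ge\lambda_0\|u\|^2$, and hence $\|u\|_{\cH}^2\le N\cB(u,u)$.

In general, take $\chi\in C_c^\infty((-1,1))$ with $\sum_{l\in\bZ}\chi^2(t-l)=1$, and take $R\ge1$. For $l\in\bZ$ and $z\in\bZ^n$, set
\[
\eta_{l,z}(x)=\chi(R^{-1}\log x_d-l)\prod_{i=1}^n\chi\big(e^{-R(l+2)}x_i-z_i\big).
\]
Then $\sum\eta_{l,z}^2=1$ and $\sum|\nabla\eta_{l,z}|^2\le NR^{-2}$. The supports have hyperbolic diameter at most $N_R$, so on each of them $\sigma$ differs from a constant by at most $N_R\gamma_0$. Therefore
\[
\cB(\eta_{l,z}u,\eta_{l,z}u)\ge(1-N_R\gamma_0)\lambda_0\|\eta_{l,z}u\|^2 .
\]
Summing and using \eqref{ims}, we obtain
\[
\cB(u,u)\ge\big((1-N_R\gamma_0)\lambda_0-NR^{-2}\big)\|u\|^2 .
\]
It remains to choose $R$ large and then $\gamma_0$ small.
\end{proof}

\begin{lemma}\label{lem_noncrit}
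The following holds if $\gamma_0$ is small enough.

$(i)$ For $F\in T^1_2$, there is $w$ with $\cL(x_dw)=x_dF$ and $\|w\|_{T^3_2}\le N\|F\|_{T^1_2}$.

$(ii)$ For $c>0$ and $f\in T^0_2$, there is $w$ with $(L+c)w=f$ and $\|w\|_{T^2_2}\le N_c\|f\|_{T^0_2}$.

$(iii)$ If $\cL u=0$ and $|u|\le C\min\{1,x_d\}$ for some $C$, then $u=0$.
\end{lemma}

\begin{proof}
Choose $\kappa\in(0,1/2)$ and $\lambda$ with
\[
\max\{1+\kappa,\ n/2-1+\kappa\}^2<\lambda<\lambda_0,
\]
and take $\gamma_0$ from Lemma \ref{lem_coercive}. For $s\in[0,1]$ and small $\varepsilon>0$, let
\[
\omega_s=x_d^{n/2-s}\Phi^{-n/2-\kappa},\qquad \Phi=(1+\varepsilon^2|x'|^2+x_d^2)^{1/2}.
\]
These weights are bounded, and
\[
-s-\kappa\le\cD_d\log\omega_s\le n/2-s,\qquad|\cD_i\log\omega_s|\le N\varepsilon .
\]
We fix $\varepsilon$ so that $\sup|\nabla\log\omega_s|^2<\lambda$ for $s=1$ and $s=1-\kappa$. Apply \eqref{ims} with $\eta=\omega_s$, which is justified by density when $\omega_su\in\cH$. For these two values of $s$ we get
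\begin{equation}\label{agmon}
\|\omega_su\|\le N\|\omega_s\cL u\|\quad\text{whenever }\omega_su\in\cH .
\end{equation}

$(i)$ First let $F$ have compact support. By the Lax--Milgram theorem there is $u\in\cH$ with $\cL u=x_dF$. For $w=u/x_d$, \eqref{agmon} with $s=1$ reads
\[
\int|w|^2\Phi^{-n-2\kappa}\,d\mu\le N\int|F|^2\Phi^{-n-2\kappa}\,d\mu\le N\|F\|_{T^0_2}^2 .
\]
In the last step we summed \eqref{carleson} over dyadic radii. The same argument applies to all translates and dilates of the weight. Hence
\[
\int_{B_r^+(x_0)}|w|^2\,d\mu\le Nr^n\|F\|^2_{T^0_2}
\]
for all $x_0$ and $r$, and \eqref{schauder} gives the estimate. For general $F$, apply this to $\chi_lF$ and pass to a limit.

$(ii)$ By Hardy's inequality, $\|\cD_du\|^2\ge(n^2/4)\|u\|^2$. So the form of $L+c$ is bounded below by $(n^2/4+c)\|u\|^2$. For small $\varepsilon$ we have $|\nabla\log\omega_0|^2\le n^2/4+c/2$. Now repeat the proof of $(i)$ with $s=0$.

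$(iii)$ By \eqref{schauder}, $|\cD u|\le NC\min\{1,x_d\}$. Thus $\omega_{1-\kappa}u\in\cH$, and \eqref{agmon} gives $u=0$.
\end{proof}

\section{Linear systems at the critical weight}\label{sec_linear}

We begin with the algebraic properties of the spaces.

\begin{lemma}\label{lem_alg}
$(i)$ $\|vf\|_{\cY}\le N\|v\|_{\cA}\|f\|_{\cY}$ and $\|vw\|_{\cA}\le N\|v\|_{\cA}\|w\|_{\cA}$.

$(ii)$ $\|\cD_\alpha v\|_{\cY}+\|\cD_\alpha\cD_\beta v\|_{\cY}\le N[v]$.

$(iii)$ Let $c$ be smooth near a compact convex set $K$. Then $v\mapsto c(v)$ is bounded and Lipschitz on bounded sets of $K$-valued functions in $\cA$.
\end{lemma}

\begin{proof}
Since $v\cD_\alpha F=\cD_\alpha(vF)-F\cD_\alpha v$, \eqref{prod} gives
\[
\|vf\|_{\cY}\le N(\sup|v|+\|\cD v\|_{T^1_2})\|f\|_{\cY}.
\]
This and the product rule prove $(i)$. With the chain rule, it also shows that $c(v)$ is bounded in $\cA$. The Lipschitz bound follows from
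\[
c(v)-c(w)=(v-w)\int_0^1c'(w+t(v-w))\,dt .
\]
In $(ii)$, the bounds for $\cD_\alpha\cD_\beta v$ and $\cD_dv$ hold by definition. For the remaining derivatives, use $\cD_iv=\cD_d\cD_iv-\cD_i\cD_dv$.
\end{proof}

In particular, $L$ and $\sigma_{ki}B_k\cD_i$ map $\cA$ into $\cY$, and $\cL$ maps $\cX$ into $\cY$.

\begin{lemma}\label{lem_trace}
Let $v\in\cA$, and write $\cD_dv=h+\cD_\alpha F_\alpha$ with $h\in T^0_1$ and $F\in T^1_2$. Then $v$ has a nontangential limit $\phi$ almost everywhere, and
\begin{equation}\label{traceformula}
\int_{\bR^n}\phi\,\zeta(\cdot,0)\,dx'=\int\big(F_\alpha\cD_\alpha\zeta-h\zeta-v\cD_d\zeta\big)\,d\mu
\quad\text{for all }\zeta\in C_c^\infty(\bR^d).
\end{equation}
If $v\in T^2_2$, then $\phi=0$.
\end{lemma}

\begin{proof}
Let $\vartheta_l=1-\zeta_0(lx_d)$. The functions $\int_0^\infty vD_d\vartheta_l\,dx_d$ are bounded on $\bR^n$. Let $\phi$ be a weak$^*$ limit point. Test the equation for $\cD_dv$ with $\zeta\vartheta_l$ against $\mu$. The term $\int F_d\,\zeta\,\cD_d\vartheta_l\,d\mu$ tends to zero by the Cauchy--Schwarz inequality and \eqref{carleson}. Since $|\cD\zeta|\le N_\zeta x_d$, the other terms converge, and we obtain \eqref{traceformula}.

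Let $k_0=|h|+|F|^2+|\cD v|^2$. By \eqref{carleson}, the functions $K_t(x')=\int_0^tk_0\,dx_d/x_d$ are locally integrable, and they decrease to zero almost everywhere as $t\to0$. At a Lebesgue point $x_0$ of $K_t$,
\[
\limsup_{r\to0}r^{-n}\int_{B_r^+(x_0)}k_0\,d\mu\le NK_t(x_0).
\]
So the left side vanishes for almost every $x_0$. Fix such an $x_0$ which is also a Lebesgue point of $\phi$.

The functions $v(x_0+r\,\cdot)$ are bounded in $T^2_\infty$. Any limit as $r\to0$ has zero gradient, so it is a constant $c$. Passing to the limit in the rescaled identity \eqref{traceformula} gives $c=\phi(x_0)$. Thus $v(x_0+r\,\cdot)\to\phi(x_0)$ locally uniformly in $\bR^d_+$, which is nontangential convergence. If $v\in T^2_2$, we add $|v|^2$ to $k_0$ and find $c=0$.
\end{proof}

Fix an even nonnegative $\eta\in C_c^\infty(\bR^n)$ with unit integral. Write $\eta_t=t^{-n}\eta(\cdot/t)$, and set $\cE\phi(x)=\phi*\eta_{x_d}(x')$.

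\begin{lemma}\label{lem_ext}
If $\phi\in L_\infty(\bR^n)$, then $\cE\phi\in\cA$, $\Tr\cE\phi=\phi$, and $[\cE\phi]\le N[\phi]_{\BMO}$.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\bR^n)$ have integral zero. By the Fefferman--Stein estimate \cite{FS72},
\[
\int_{B^+_r(x_0)}|\phi*\psi_{x_d}|^2\,d\mu\le N_\psi r^n[\phi]^2_{\BMO}.
\]
All $\cD$-derivatives of $\phi*\psi_{x_d}$ have the same form. By the Sobolev embedding on each $W_Q$, we get $\|\phi*\psi_{x_d}\|_{T^1_2}\le N_\psi[\phi]_{\BMO}$. This applies to $\cD\cE\phi$ and to $F_i=-\phi*(x_i\eta)_{x_d}$, and we have $\cD_d\cE\phi=\cD_iF_i$. Finally, $\cE\phi$ converges nontangentially to $\phi$ at Lebesgue points.
\end{proof}

Next we solve the scalar equation.

\begin{lemma}\label{lem_scalar}
For $f\in\cY$, there is $v\in\cA$ with $Lv=f$, $\Tr v=0$, and $\|v\|_{\cA}\le N\|f\|_{\cY}$.
\end{lemma}

\begin{proof}
Write $f=h+\cD_\alpha F_\alpha$. We may assume $\|h\|_{T^0_1}+\|F\|_{T^1_2}\le1$. In the first two steps, $h$ and $F$ have compact support in $\bR^d_+$.

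\textbf{1.} \emph{The uniform bound.} A computation gives
\[
L(x_d^n\omega)=-x_d^{n+2}\Big(D_d^2\omega+\frac{n+1}{x_d}D_d\omega+D_i(a_{ij}D_j\omega)\Big).
\]
Put $x_d=|z|$ with $z\in\bR^{n+2}$. The expression in parentheses becomes $\Delta_z\omega+D_i(a_{ij}D_j\omega)$. This is a symmetric uniformly elliptic operator in divergence form in $\bR^{2n+2}$, invariant under rotations of $z$. Its fundamental solution is symmetric and is bounded by $N|X-Y|^{-2n}$ \cite{LSW63}.

For bounded $\psi$ with compact support in $\bR^d_+$, let $\omega$ be the potential of $x_d^{-n-2}\psi$, and put $\cG\psi=x_d^n\omega$. Then $L\cG\psi=\psi$, and $\cG$ is symmetric with respect to $dV$.

Suppose that $|\psi|\le1$ and that $\psi$ is supported in $W^*_Q$, where $Q$ is the unit cube. Then $|\omega|\le N(1+|x|)^{-2n}$. We use the De Giorgi--Nash estimate at the scale $1+|x|$, and then the interior gradient estimate at the scale $x_d$. For some $\delta=\delta(d,\nu)>0$ this gives
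\[
|\cD\omega|\le Nx_d^\delta(1+|x|)^{-2n-\delta},
\]
so $\int|\cD\omega|\,d\mu\le N$. Let $v=\cG f$. By symmetry and \eqref{carleson},
\[
\Big|\int v\psi\,dV\Big|=\Big|\int f\omega\,d\mu\Big|
=\Big|\int(h\omega-F_\alpha\cD_\alpha\omega)\,d\mu\Big|\le N .
\]
Hence $\int_{W_Q^*}|v|\,d\mu\le N|Q|$. By scaling, this holds for every $Q$, and \eqref{schauder} gives $\|v\|_{T^2_\infty}\le N$.

\textbf{2.} \emph{The Carleson bound.} Near the boundary, $v$ and $\cD v$ are $O(x_d^n)$. Take $\zeta\in C_c^\infty(\bR^d)$ equal to $1$ on the unit ball. Testing the equation with $\zeta^2v$ against $\mu$, we find
\[
\int\zeta^2|\nabla v|^2\,d\mu=\int\Big(n\zeta v^2\cD_d\zeta-2\zeta v\langle\nabla\zeta,\nabla v\rangle+h\zeta^2v-F_\alpha\cD_\alpha(\zeta^2v)\Big)\,d\mu .
\]
Since $|v|\le N$ and $|\cD\zeta|\le Nx_d$, Young's inequality and \eqref{carleson} give $\int\zeta^2|\cD v|^2\,d\mu\le N$. By scaling,
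\[
\int_{B^+_r(x_0)}|\cD v|^2\,d\mu\le Nr^n .
\]
Apply \eqref{schauder} to $v$ minus its mean on $W_Q^*$, and use Poincar\'e's inequality. This yields $\|\cD v\|_{T^1_2}\le N$. Finally, the equation can be written as
\begin{equation}\label{vertical}
n\cD_dv=h+\cD_d(F_d+\cD_dv)+\cD_i(F_i+a_{ij}\cD_jv),
\end{equation}
so $\|v\|_{\cA}\le N$.

\textbf{3.} \emph{General data.} We have $\chi_lf=h_l+\cD_\alpha(\chi_lF_\alpha)$, where $h_l=\chi_lh-F_\alpha\cD_\alpha\chi_l$. These representations are uniformly bounded. So a subsequence of $v_l=\cG(\chi_lf)$ converges in $C^2_{\rm loc}$ to a solution $v$ with $\|v\|_{\cA}\le N$.

Write \eqref{traceformula} for $v_l$, using \eqref{vertical} and $\Tr v_l=0$. By the Cauchy--Schwarz inequality, $h_l\to h$ in $L_1(d\mu)$ on bounded sets. The other terms converge by dominated convergence, because $|\cD\zeta|\le N_\zeta x_d$. Hence $\Tr v=0$.
\end{proof}

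\begin{proof}[Proof of Theorem \ref{thm_linear}]
Let $\cX_0=\{u\in\cX:\Tr u=0\}$, a closed subspace of $\cX$. By Lemma \ref{lem_ext}, we may subtract $\cE\phi$ and assume $\phi=0$.

\textbf{1.} \emph{Existence.} Let $f=f_0+f_1$ with $\|f\|_{\cY}\le1$. By Lemma \ref{lem_scalar}, there is an $E_0$-valued $v_0\in\cA$ with $Lv_0=f_0$ and $\Tr v_0=0$. The matrix $M$ is positive on $E_1$, and $B_kE_0\subset E_1$. So Lemma \ref{lem_noncrit} $(ii)$ gives an $E_1$-valued $v_1\in T^2_2$ with
\[
(L+M)v_1=f_1-\sigma_{ki}B_k\cD_iv_0 .
\]
With $F_i=\sigma_{ki}B_kv_1\in T^1_2$, we have
\[
\cL(v_0+v_1)=f+\cD_iF_i-(\cD_i\sigma_{ki})B_kv_1 .
\]
By Lemma \ref{lem_noncrit} $(i)$, there are $w_i\in T^3_2$ with $\cL(x_dw_i)=x_dF_i$. Put
\[
w=D_i(x_dw_i)=\cD_iw_i\in T^2_2 .
\]
Differentiating the equation for $x_dw_i$ with respect to $x_i$ and summing, we get
\[
\cL w=\cD_iF_i+\cD_k\big((\cD_ia_{kj})\cD_jw_i\big)-(\cD_i\sigma_{kj})B_k\cD_jw_i .
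\]

All the functions constructed have norms at most $N$. Let $u=v_0+v_1-w$. Then $\|u\|_{\cA}\le N$, and $\Tr u=0$ by Lemma \ref{lem_trace}. Each term of $\cL u-f$ is a product of two functions in $T^0_2$, one of which has norm at most $N\gamma_0$. Hence
\[
\|\cL u-f\|_{\cY}\le\|\cL u-f\|_{T^0_1}\le N\gamma_0 .
\]
Also, $Mu=\cL u-Lu-\sigma_{ki}B_k\cD_iu$ has norm at most $N$ in $\cY$. Thus $\|u\|_{\cX}\le N$.

If $N\gamma_0\le1/2$, we repeat the construction for the error and sum a geometric series. So every $f\in\cY$ equals $\cL u$ for some $u\in\cX_0$ with
\begin{equation}\label{right}
\|u\|_{\cX}\le N\|f\|_{\cY}.
\end{equation}

\textbf{2.} \emph{Uniqueness for $\sigma=I$.} Let $u\in\cX_0$ and $\cL u=0$. Let $\tilde u$ be a mollification of $u$ in $x'$. Then $\cL\tilde u=0$, all tangential derivatives of $\tilde u$ are bounded, and $\tilde u\to0$ as $x_d\to0$. In an eigenbasis of $M$, each component $y$ of $\tilde u$ therefore satisfies
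\[
|(-\cD_d^2+n\cD_d+c)y|\le Cx_d\quad\text{for }0<x_d\le1,
\]
where $c\ge0$ and $C$ is independent of $x'$. The same operator maps $x_d$ to $(n-1+c)x_d$. By the maximum principle on $(0,1)$, we get $|y|\le C'x_d$. Lemma \ref{lem_noncrit} $(iii)$ gives $\tilde u=0$, and hence $u=0$.

\textbf{3.} \emph{Uniqueness in general.} Let $\cL_t$ be the operator with the coefficient $(1-t)I+t\sigma$, for $t\in[0,1]$. Step 1 applies to each $\cL_t$ with the same constant. By Lemma \ref{lem_alg}, $\|\cL_t-\cL_s\|_{\cX_0\to\cY}\le N|t-s|$.

If $\cL_s$ is bijective, then its inverse has norm at most $N$ by \eqref{right}. So $\cL_t$ is bijective whenever $|t-s|$ is less than a fixed constant. Starting from $\cL_0$, we reach $\cL_1=\cL$ in finitely many steps.
\end{proof}

\section{Quasilinear systems}\label{sec_quasi}

Put $\cN_\sigma[u]=\cF_\sigma[u]-\cL u$.

\begin{lemma}\label{lem_nonlin}
Let $\|u\|_{\cX},\|u'\|_{\cX}\le1/2$, and let $\sigma'$ also satisfy Assumption \ref{ass_coeff}. Then
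\begin{gather*}
\|\cN_\sigma[0]\|_{\cY}\le N[\sigma],\qquad
\|\cF_\sigma[u]-\cF_{\sigma'}[u]\|_{\cY}\le N\|\sigma-\sigma'\|_{\cA},\\
\|\cN_\sigma[u]-\cN_\sigma[u']\|_{\cY}\le N\big([\sigma]+\|u\|_{\cX}+\|u'\|_{\cX}\big)\|u-u'\|_{\cX}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $q=(u_1,\cD U)$. By Assumption \ref{ass_quasi}, $H$ vanishes when $q=0$. Taylor's formula in $q$ gives
\begin{equation}\label{taylor}
\cF_\sigma[u]=A_{\alpha\beta}(U)\cD_\alpha\cD_\beta U+H_1(\sigma,u_0)q+H_2(U,\cD U)[q,q]
\end{equation}
with smooth $H_1$ and $H_2$.

In the first two terms, evaluate the coefficients at $u=0$ and drop the derivatives of $\sigma$. By Assumption \ref{ass_quasi}, the result is $\cL u+(\cD_ia_{ij})\cD_ju$. Thus $\cN_\sigma[u]$ is a finite sum of terms of three kinds, each with a smooth coefficient $c$:
\begin{itemize}
\item $c(U)z$, where $c(\sigma,0)=0$ and $z$ is a component of $u_1$, $\cD u$, or $\cD^2u$;
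\item $c(U)z$, where $z$ is a component of $\cD\sigma$ or $\cD^2\sigma$;
\item $c(U,\cD U)zz'$, where $z$ and $z'$ are components of $q$.
\end{itemize}
We use Lemma \ref{lem_alg}. For the first kind, $\|c(U)\|_{\cA}\le N\|u\|_{\cX}$ and $\|z\|_{\cY}\le N\|u\|_{\cX}$. For the second kind, $\|c(U)\|_{\cA}\le N$ and $\|z\|_{\cY}\le N[\sigma]$. The third kind is estimated in $T^0_1$ by \eqref{prod}, since $\|q\|_{T^0_2}\le N([\sigma]+\|u\|_{\cX})$.

Each factor depends on $u$ and $\sigma$ in a Lipschitz manner in the norm just used. Taking differences one factor at a time gives the bounds for $\cN_\sigma$. The same argument applied to \eqref{taylor} gives the bound for $\cF_\sigma-\cF_{\sigma'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_quasi}]
Let $S(f,\phi)$ be the solution given by Theorem \ref{thm_linear}. By Lemma \ref{lem_nonlin}, we can fix $r\in(0,1/2)$ such that, for $\gamma_0\le r$ and $\|u\|_{\cX},\|u'\|_{\cX}\le r$,
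\begin{equation}\label{contract}
\|S(\cN_\sigma[u]-\cN_\sigma[u'],0)\|_{\cX}\le\tfrac12\|u-u'\|_{\cX}.
\end{equation}
We take $\gamma_0$ and $\varepsilon_0$ small compared with $r$.

$(i)$ The map $u\mapsto S(-\cN_\sigma[u],\phi)$ is a contraction of the closed ball of radius $r$ in $\cX$. Its fixed point $u_{\sigma,\phi}$ is the only solution in that ball with trace $\phi$, and it satisfies \eqref{est1}. For $u=u_{\sigma,\phi}$ and $u'=u_{\sigma',\phi'}$, we have
\[
\cL(u-u')=\cN_\sigma[u']-\cN_\sigma[u]+\cF_{\sigma'}[u']-\cF_\sigma[u'].
\]
So \eqref{est2} follows from \eqref{contract} and Lemma \ref{lem_nonlin}.

$(ii)$ Take a smooth $\vartheta:\bR\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\tau\ge0$, put
\[
\vartheta_\tau=\vartheta(\tau+\log x_d)\,\vartheta(\tau-\log x_d),\qquad u^\tau=\vartheta_\tau u .
\]
Each $u^\tau$ is supported in a strip. Hence $u^\tau\in\cX_0$, and the map $\tau\mapsto u^\tau$ is continuous into $\cX$. Also $u^0=0$.

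The function $\cF_\sigma[u^\tau]-(1-\vartheta_\tau)\cF_\sigma[0]$ vanishes outside the set $\{\tau-1\le|\log x_d|\le\tau\}$. Its norm in $T^0_\infty$ is at most $N(\varepsilon_0+\gamma_0)$, and therefore so is its norm in $T^0_1$. Since $\vartheta_\tau$ is bounded in $\cA$, we obtain
\[
\|\cF_\sigma[u^\tau]\|_{\cY}\le N(\varepsilon_0+\gamma_0)
\]
with $N$ independent of $\tau$.

Now $u^\tau=S(\cF_\sigma[u^\tau]-\cN_\sigma[u^\tau],0)$. As long as $\|u^\tau\|_{\cX}\le r$, \eqref{contract} gives
\[
\|u^\tau\|_{\cX}\le N(\varepsilon_0+\gamma_0)+\tfrac12\|u^\tau\|_{\cX},
\]
and so $\|u^\tau\|_{\cX}\le r/2$. By continuity, this bound holds for all $\tau$. Letting $\tau\to\infty$, we find $u\in\cX$ and $\|u\|_{\cX}\le r/2$. Its trace $\phi$ satisfies $\|\phi\|_{L_\infty}\le\varepsilon_0$. By uniqueness in the ball, $u=u_{\sigma,\phi}$.
\end{proof}

\section{Einstein metrics}\label{sec_einstein}

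Let $E$ be the space of symmetric $d\times d$ matrices with the Frobenius product. Given $\sigma$ and an $E$-valued $u$ with $|u|<1$, define a frame by $e_k=\sigma_{ki}\cD_i$ and $e_d=\cD_d$. Define two metrics by
\[
\hat g^{-1}=e_\alpha\otimes e_\alpha,\qquad g^{-1}=(\delta_{\alpha\beta}+u_{\alpha\beta})\,e_\alpha\otimes e_\beta .
\]
Let $\xi=\tr_g(\nabla^g-\nabla^{\hat g})$. This vector field vanishes exactly when the identity is a harmonic map from $g$ to $\hat g$. We set
\begin{equation}\label{deturck}
\cF_\sigma[u]_{\alpha\beta}=\big(\mathrm{Lie}_\xi\,g-2\Ric(g)-2ng\big)(e_\alpha,e_\beta).
\end{equation}

\begin{lemma}\label{lem_verify}
The expression \eqref{deturck} has the form \eqref{quasi} and satisfies Assumptions \ref{ass_struct} and \ref{ass_quasi}, with
\[
E_0=\{u:\ u_{\alpha d}=0\text{ for all }\alpha,\ \tr u=0\}.
\]
\end{lemma}

\begin{proof}
The expression is quasilinear of second order in $(\sigma,u)$, and it commutes with horizontal translations and dilations. So it has the form \eqref{quasi}. For constant $\sigma$, a linear change of $x'$ reduces to $\sigma=I$, which we now assume.

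If $u\in E_0$ is constant, then $g=x_d^{-2}\diag(G,1)$ with $G^{-1}=(\delta_{ij}+u_{ij})$. This metric is hyperbolic, and $\xi=(n-\tr G^{-1})e_d=0$. Thus $\cF_I[u]=0$.

To first order, $g=g_0-u$. The standard linearization of the gauged Einstein operator \cite{GL91} therefore gives
\[
\cL u=\nabla^*\nabla u-2u+2(\tr u)I .
\]
The connection of $g_0$ is given by $\nabla_{e_k}e_j=\delta_{kj}e_d$, $\nabla_{e_k}e_d=-e_k$, and $\nabla_{e_d}e_\alpha=0$. Let $R_k$ be the skew-symmetric matrix of $\nabla_{e_k}$ in this frame, and put $J_ku=R_ku-uR_k$. Then
\[
\nabla^*\nabla=-\cD_d^2+n\cD_d-\sum_k(\cD_k+J_k)^2 .
\]
The $(i,j)$, $(i,d)$, and $(d,d)$ entries of $-\sum_kJ_k^2u$ are
\[
2u_{ij}-2u_{dd}\delta_{ij},\qquad(n+3)u_{id},\qquad 2nu_{dd}-2u_{kk}.
\]
So $\cL$ has the form \eqref{system}, with $B_k=-2J_k$ and
\[
(Mu)_{ij}=2u_{kk}\delta_{ij},\qquad(Mu)_{id}=(n+1)u_{id},\qquad(Mu)_{dd}=2nu_{dd}.
\]
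Hence $M$ is symmetric and nonnegative, with kernel $E_0$. Each $B_k$ is skew-symmetric. It maps $E_0$ to matrices whose only nonzero entries are the $(i,d)$ and $(d,i)$ entries, and these lie in $E_1$.

It remains to check coercivity. The operator $\cL$ preserves the splitting into trace-free and pure trace parts. Kato's and Hardy's inequalities give $\|\nabla u\|^2\ge(n^2/4)\|u\|^2$. For trace-free $u$, commuting covariant derivatives gives Koiso's inequality
\[
\|\nabla u\|^2\ge\int\nabla_\alpha u_{\beta\gamma}\nabla_\beta u_{\alpha\gamma}\,dV=\|\operatorname{div}u\|^2+d\|u\|^2 .
\]
On the pure trace part, $\cL=\nabla^*\nabla+2n$. So we may take $\lambda_0=\max\{n-1,\ n^2/4-2\}$. For $n\ge3$, this exceeds $\max\{1,(n/2-1)^2\}$.
\end{proof}

We will use the Omori--Yau maximum principle \cite{Y75} in the following form. On a complete manifold with bounded curvature, a bounded nonnegative function $w$ with $\Delta w\ge cw$ for some $c>0$ is zero.

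\begin{lemma}\label{lem_gauge}
Suppose that $\sigma$ is smooth and all its $\cD$-derivatives are bounded. Let $u\in\cX$ solve $\cF_\sigma[u]=0$, with $[\sigma]+\|u\|_{\cX}$ small enough. Then $g$ is a smooth complete Einstein metric, $\xi=0$, and the frame components of $\cW$ satisfy
\[
\|\cW\|_{T^0_2}\le N([\sigma]+\|u\|_{\cX}).
\]
\end{lemma}

\begin{proof}
The metric $g$ is comparable to $g_0$, so it is complete. The components of $\cW$ are smooth functions of $(U,\cD U,\cD^2U)$. They vanish when $u_1$, $\cD U$, and $\cD^2U$ vanish, because they then agree with those of a hyperbolic metric. This proves the estimate. In particular, $\Ric(g)\le-\frac n2g$.

As a system for $g$, the equation has the scalar principal part $g^{\alpha\beta}D_{\alpha\beta}$. So $g$ is smooth by the Schauder estimates. Apply the contracted Bianchi identity to $2\Ric(g)+2ng=\mathrm{Lie}_\xi g$. We obtain $\Delta_g\xi+\Ric(\xi)=0$, and hence $\Delta_g|\xi|^2\ge n|\xi|^2$. Since $|\xi|_g$ is bounded, $\xi=0$. Therefore $\Ric(g)=-ng$.
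\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bmo}]
Let $\sigma=\cE(G^{-1/2})$. It satisfies \eqref{ellip}, and all its $\cD$-derivatives are bounded. By Lemma \ref{lem_ext}, $\Tr\sigma=G^{-1/2}$ and $[\sigma]\le N[G]_{\BMO}$. Let $u=u_{\sigma,0}$.

For small $\gamma_1$, Lemma \ref{lem_gauge} and \eqref{est1} show that $g$ is a complete Einstein metric satisfying \eqref{weyl}. Since $\Tr u=0$, the nontangential limit of $x_d^2g$ is $\diag(G,1)$. The Lipschitz bound follows from \eqref{est2} and $\|\sigma-\sigma'\|_{\cA}\le N\|G-G'\|_{L_\infty}$.

By Theorem \ref{thm_quasi} $(ii)$, the construction commutes with horizontal translations when $\gamma_1$ is small. Thus
\[
|\bar g_G(x'+y',x_d)-\bar g_G(x',x_d)|\le N\|G(\cdot+y')-G\|_{L_\infty}.
\]
If $G$ is uniformly continuous, the functions $\bar g_G(\cdot,x_d)$ are therefore equicontinuous. They converge almost everywhere as $x_d\to0$, so they converge locally uniformly.
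\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_class}]
Here $\sigma=I$, so $\hat g=g_0$. The $C^{m,1/2}$ norm of a tensor is equivalent to the $T^m_\infty$ norm of its components in the frame $e_\alpha$.

$(i)$ Let $g_\phi$ be the metric associated with $u_{I,\phi}$. All assertions except the last follow from Theorem \ref{thm_quasi} and Lemma \ref{lem_gauge}. The latter also shows that the identity is harmonic from $g_\phi$ to $g_0$.

Let $P$ be an isometry of $g_0$. Then $P^*g_\phi$ solves the same gauged equation, and it lies within $N\varepsilon_1$ of $g_0$ in $C^{2,1/2}$. Away from one boundary point, $P$ is conformal up to the boundary and preserves nontangential approach. So the corresponding $u$ has trace $P^*\phi$. For small $\varepsilon_1$, Theorem \ref{thm_quasi} $(ii)$ gives $P^*g_\phi=g_{P^*\phi}$.

$(ii)$ We look for a harmonic map from $g$ to $g_0$ of the form $\Psi=\exp Z$, where $Z$ is a vector field and $\exp$ is the exponential map of $g_0$. After parallel transport to the base point, the tension field is a smooth function of $(g,Z)\in C^{2,1/2}\times C^{3,1/2}$ with values in $C^{1,1/2}$. Its derivative in $Z$ at $(g_0,0)$ is $-(\nabla^*\nabla+n)$. This operator is an isomorphism from $C^{3,1/2}$ to $C^{1,1/2}$, by Kato's inequality, the maximum principle, and the Schauder estimates.

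The implicit function theorem gives a harmonic $\Psi$ with $\|Z\|_{C^{3,1/2}}\le N\varepsilon_2$. It is a local diffeomorphism that distorts $g_0$ by a bounded factor. Hence it is a covering, and so a diffeomorphism. The metric $(\Psi^{-1})^*g$ is Einstein, has $\xi=0$, and lies within $N\varepsilon_2$ of $g_0$. By Theorem \ref{thm_quasi} $(ii)$, it equals $g_\phi$ for some $\phi$ with $\|\phi\|_{L_\infty}\le N\varepsilon_2\le\varepsilon_1$.

For uniqueness, it suffices to show that $g_\phi=\Theta^*g_{\phi'}$ with $\Theta$ bounded implies that $\Theta$ is the identity. Both $\Theta$ and the identity are harmonic from $g_\phi$ to $g_0$. Let $\rho(x)$ be the $g_0$-distance from $x$ to $\Theta(x)$. The Hessian of the hyperbolic distance function satisfies
\[
\nabla^2\mathrm{dist}\big((v,w),(v,w)\big)\ge\tanh(\mathrm{dist}/2)\,\big(|v^\perp|^2+|w^\perp|^2\big),
\]
where $\perp$ denotes the component normal to the connecting geodesic. We sum over a $g_\phi$-orthonormal frame and use that $g_\phi$ is close to $g_0$. This gives $\Delta_{g_\phi}\rho\ge\frac n2\tanh(\rho/2)$ where $\rho>0$. Therefore
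\[
\Delta_{g_\phi}(\cosh\rho-1)\ge\tfrac n2(\cosh\rho-1).
\]
Since $\rho$ is bounded, $\rho=0$. Thus $g_\phi=g_{\phi'}$, and taking traces gives $\phi=\phi'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_klein}]
The first assertion follows from $P^*g_\phi=g_{P^*\phi}$. For the second, write the lifted metric as $g=\Psi^*g_\phi$. For $P\in\Gamma$, we have
\[
g=P^*g=(P^{-1}\Psi P)^*g_{P^*\phi}.
\]
By the uniqueness in Theorem \ref{thm_class} $(ii)$, $P^*\phi=\phi$ and $P^{-1}\Psi P=\Psi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_beltrami}]
We use the following classical facts; see \cite{M68,IM01}. A bi-Lipschitz self-map of hyperbolic space has a quasiconformal boundary map. A family of such maps with a common constant is precompact if the boundary maps converge to a homeomorphism, and the boundary maps then pass to the limit. Quasiconformal maps are differentiable with invertible derivative almost everywhere. Normalized $K$-quasiconformal maps of $\bR^n$ subconverge to similarities as $K\to1$.

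\textbf{1.} Suppose that $\|\phi\|_{L_\infty}\le\varepsilon_1$ and that the Weyl tensor of $g_\phi$ vanishes. Then there is an isometry $F$ from $g_\phi$ to $g_0$, and it is bi-Lipschitz for $g_0$. We may assume that its boundary map $f$ fixes $\infty$.

Let $x_0$ be a point where $Df$ exists and is invertible, and where $x_d^2g_\phi$ has the nontangential limit $\diag(G(x_0),1)$. The maps $(F(x_0+r\,\cdot)-f(x_0))/r$ subconverge as $r\to0$. The limit is an isometry from $x_d^{-2}\diag(G(x_0),1)$ to $g_0$ with boundary map $Df(x_0)$. Hence $Df(x_0)G(x_0)^{-1/2}$ is a similarity. That is, $(Df)^TDf$ is a multiple of $G$ at $x_0$.

\textbf{2.} Conversely, let $f$ be as in the statement. Its dilatation tends to $1$ as $\varepsilon_3\to0$. Following Beurling and Ahlfors, define
\[
F(x)=\big(\cE f(x),\ n^{-1/2}x_d\,|D_{x'}\cE f(x)|\big),
\]
with the Frobenius norm. If $f$ is a similarity, then $F$ is an isometry of $g_0$. The map $f\mapsto F$ is compatible with translations and dilations of the source and with similarities of the target. Near a similarity, it is continuous from locally uniform convergence to local $C^4$ convergence.

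By compactness, $\|F^*g_0-g_0\|_{C^{2,1/2}}\le\varepsilon_2$ when $\varepsilon_3$ is small. Then $F$ is a bi-Lipschitz diffeomorphism with boundary map $f$. By Theorem \ref{thm_class} $(ii)$, $F^*g_0=\Psi^*g_{\phi'}$ for some $\phi'$ and some bounded $\Psi$. So $F\circ\Psi^{-1}$ is an isometry from $g_{\phi'}$ to $g_0$ with boundary map $f$. By Step 1, $(Df)^TDf$ is a multiple of $(I+\phi')^{-1}$ almost everywhere. Hence $\phi'=\phi$, and $g_\phi$ is hyperbolic.
\end{proof}

\end{document}
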